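# Partial Regression on Latent Two-Way Heterogeneity: Rates, Estimation, Limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Panel and network regressions often let the outcome and the regressor depend on an unknown smooth function of an unobserved unit type and an unobserved period type. We determine how accurately the slope can be estimated under smoothness alone. For an $n\times n$ array with $d$-dimensional types and Hölder smoothness $s$, the minimax rate is $n^{-2s/d}$ if $s<d/4$, $(\log n/n^3)^{s/(2s+d)}$ if $d/4<s<d$, and $(\log n)/n$ if $s\ge d$. These rates are exact up to constants. The parametric rate is unattainable at every finite smoothness and for every shape of a growing panel. The optimal estimator is a partial regression whose residualizing matrix is selected from the data, and it allows unknown heteroskedasticity. The lower bounds already hold for homoskedastic Gaussian errors.

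**Key words:** fixed effects; Frisch–Waugh–Lovell regression; graphon; latent confounding; minimax rate; panel data.

## 1. Introduction

Regressions on arrays, such as patients by visits or buyers by sellers, are exposed to confounders that vary along both dimensions. Additive fixed effects remove confounders of the form $a_i+b_t$, and interactive fixed effects remove those of the form $a_i^\top b_t$ (Bai, 2009). Both impose a functional form on variables that are never observed. A natural alternative lets the confounder be an unknown smooth function $g(a_i,b_t)$. Zeleneev (2020) studies this model for networks, and Freeman and Weidner (2023) study it for panels.

Consistent estimators of the slope are available. Some attain the parametric rate under further conditions, typically conditions that allow the types or the confounder to be recovered (Beyhum and Mugnier, 2024; Freeman and Kristensen, 2026). To our knowledge, two basic questions have remained open. Does enough smoothness by itself deliver the parametric rate? If not, what is the best possible rate?

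We start from an idea that Liu, Thomas, Holman and Li (2025) use to combine a trial with external controls. They leave a complex baseline unspecified, model only a simple difference, and cancel the baseline by regressing residuals on residuals, in the tradition of Frisch, Waugh, Lovell and Robinson (1988). Their conditioning variables are observed, whereas ours are latent. We show that a matrix that cancels the baseline can still be selected from the data, and that selecting it can cost much less than estimating the baseline. We define the model (Section 2) and give the minimax rate, which answers the first question in the negative (Section 3). We then construct the estimator (Section 4) and extend the results to other panel shapes and to weighted treatment effects (Section 5). All proofs are in the Supplementary Material.

## 2. Model and estimand

### 2.1 Notation and assumptions

For $i=1,\dots,N$ and $t=1,\dots,T$ we observe
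$$X_{it}=h(a_i,b_t)+V_{it},\qquad Y_{it}=\beta X_{it}+g(a_i,b_t)+U_{it}. \tag{1}$$
The types $a_i,b_t\in[0,1]^d$ are unobserved and unrestricted. We treat them as parameters; if they are random, we condition on them. By transposing the array we may assume $N\ge T$.

**Assumption 1 (Smooth baselines).** Let $s>0$ and $r=\lceil s\rceil-1$. The functions $g$ and $h$ and their partial derivatives up to order $r$ are bounded by $L$. The derivatives of order $r$ are $(s-r)$-Hölder with constant $L$.

**Assumption 2 (Exogenous errors).** The pairs $(U_{it},V_{it})$ are independent across cells and have mean zero. They satisfy $\mathbb E[U_{it}V_{it}]=0$, $\mathbb E\exp(U_{it}^2/4)\le2$ and $\mathbb E\exp(V_{it}^2/4)\le 2$. Their laws are unknown and may vary across cells.

**Assumption 3 (Residual variation).** $(NT)^{-1}\sum_{i,t}\mathbb E V_{it}^2\ge1/2$, and $|\beta|\le1$.

The numerical constants are normalizations, and the upper bounds hold with any other fixed values.

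### 2.2 Minimax risk

The estimand is $\beta$, and its minimax risk is
$$\mathcal R_{N,T}=\inf_{\widehat\beta}\ \sup\ \mathbb E|\widehat\beta-\beta|.$$
The supremum runs over all slopes, types, baselines and error laws that satisfy Assumptions 1–3. The parametric rate is $(NT)^{-1/2}$.

Constants $c$ and $C$ depend only on $(s,d,L)$ and on any stated restriction on the panel shape. We identify arrays with vectors in $\mathbb R^{NT}$, with inner product $\langle\cdot,\cdot\rangle$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm.

## 3. The minimax rate

### 3.1 Main result

**Theorem 1.** Let $T=n$ and let $N/T$ be bounded. For all large $n$,
$$\mathcal R_{N,T}\asymp\begin{cases}n^{-2s/d}, & s<d/4,\\[2pt] (\log n/n^{3})^{s/(2s+d)}, & d/4<s<d,\\[2pt] (\log n)/n, & s\ge d.\end{cases}$$
At $s=d/4$, the risk lies between $cn^{-1/2}$ and $Cn^{-1/2}(\log n)^{1/6}$. The lower bounds hold even if the errors are homoskedastic and Gaussian, with $U$ independent of $V$.

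The lower bounds are proved in probability, so they also exclude uniformly root-$NT$ consistent estimators. For $s>d/4$, they remain valid when the types are drawn independently from a known distribution, which may depend on $n$.

### 3.2 Connection to existing work

The bound of Freeman and Weidner (2023) for least squares with a growing number of factors does not improve on $n^{-1/2}$. Bonhomme, Lamadon and Manresa (2022) and Beyhum and Mugnier (2024) cluster on moments that are assumed to reveal the types. Theorem 1 shows that some assumption beyond smoothness is necessary for a uniform parametric rate. It also separates model (1) from models with a fixed number of factors. In those models the rate $1/n$ is attainable whatever the strength of the factors (Armstrong, Weidner and Zeleneev, 2022; see also Zhu, 2019).

Doubly robust methods for latent factor models bound the bias by a product of two baseline estimation errors (Abadie et al., 2024). The natural benchmarks for that product are the mean squared errors of graphon estimation. These are $n^{-2s/(2s+d)}$ for spectral methods (Xu, 2018) and, when $d=1$, the optimal $n^{-2s/(s+1)}+(\log n)/n$ (Gao, Lu and Zhou, 2015). Table 1 shows that the slope can be estimated polynomially faster than even the optimal product when $s<d=1$.

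**Table 1.** Exponents of $1/n$ for $d=1$, ignoring logarithms.

| $s$ | 1/8 | 1/4 | 1/2 | 3/4 | 1 | 2 |
|---|---|---|---|---|---|---|
| Product of spectral errors | 0.20 | 0.33 | 0.50 | 0.60 | 0.67 | 0.80 |
| Product of optimal graphon errors | 0.22 | 0.40 | 0.67 | 0.86 | 1 | 1 |
| Minimax slope, latent types | 0.25 | 0.50 | 0.75 | 0.90 | 1 | 1 |
| Slope, observed types (Section 4.1) | 0.25 | 0.50 | 1 | 1 | 1 | 1 |

With observed covariates, improvements over product bounds are familiar from Robins et al. (2008). Sharp recent results for rough designs are due to Aronow and Lopatto (2026) and Dobriban et al. (2026). Those methods use the covariates to compare observations, which is not possible here.

### 3.3 Source of the lower bounds

Suppose that $X$ and $Y$ share a faint checkerboard pattern with $k$ row types and $k$ column types, and that its entries have variance $\rho$. Smoothness permits $\rho\asymp k^{-2s/d}$. If the pattern cannot be distinguished from independent noise, then the covariance it induces cannot be distinguished from a slope of order $\rho$.

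The unknown types carry entropy of order $n\log k$. We show that this hides a Hadamard pattern up to $\rho\asymp(\log k)/n$. For larger $k$, it hides a random pattern up to $\rho\asymp k\sqrt{\log k}/n^{3/2}$. These calculations use the second moment method, as developed for planted partitions by Banks et al. (2016, 2018). The regime $s\le d/4$ adapts the moment matching argument of Wang et al. (2008).

## 4. Estimation

### 4.1 Known types

We seek a positive semidefinite matrix $Q$ that nearly annihilates smooth baselines and has unit diagonal. The unit diagonal makes the expected contribution of the noise the same for every such $Q$, whatever the error variances. This is the principle behind leave-out estimation (Kline, Saggio and Sølvsten, 2020). Leverages can equal one when the types are arbitrary, so we fill the diagonal over several scales.

Fix $k=2^{Jd}\le N$. For $0\le j\le J$, partition $[0,1]^d$ into $2^{jd}$ dyadic cubes. Let $\mathcal P_j\subset\mathbb R^N$ consist of the vectors $(f(a_i))_i$ for which $f$ is a polynomial of degree at most $r$ on each cube. Start from $W_J=I$. For $j=J,\dots,0$, let $P_j$ be the orthogonal projection onto $W_j^{1/2}\mathcal P_j$, and set
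$$A_j=W_j^{1/2}(I-P_j)W_j^{1/2},\qquad W_{j-1}=W_j\operatorname{diag}(P_j).$$
Here $\operatorname{diag}$ denotes the diagonal part. Each level passes its unused weight to the next coarser level.

Put $A=\sum_{j=0}^JA_j+W_{-1}$. Let $\Pi$ be the $T\times T$ orthogonal projection onto the level-$J$ piecewise polynomials in $b_t$. The residualizer $Q=Q(a,b)$ acts on an array $M$ by
$$QM=M(I-\Pi)+AM\Pi. \tag{2}$$

**Lemma 1.** For any types, $Q$ is positive semidefinite with unit diagonal, $\|Q\|\le C$, and $\|Q-I\|_F^2\le Ck^2$. If $M_{it}=f(a_i,b_t)$ and $f$ satisfies Assumption 1, then
$$\langle M,QM\rangle\le C\{NTk^{-2s/d}+T\log(2k)\}.$$
The logarithm can be omitted when $s>d/2$.

Regressing $Q^{1/2}Y$ on $Q^{1/2}X$ gives
$$\widehat\beta(Q)=\frac{\langle X,QY\rangle}{\langle X,QX\rangle}. \tag{3}$$
We truncate (3) to $[-1,1]$ and set it to zero if the denominator vanishes. If the types are known, $N=T=n$ and $k\asymp n$, then Lemma 1 and Lemma 2 below give the rate $n^{-2s/d}+n^{-1}$ for $s\ne d/2$.

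### 4.2 Unknown types

When the types are unknown, we search over them, as Gao, Lu and Zhou (2015) do for graphons. The object we select is a residualizer rather than a fitted baseline. Let $k$ be the largest power of $2^d$ not exceeding
$$\min\{N,\ (NT^2/\log T)^{d/(4s+2d)}\}.$$
The procedure has three steps.

1. Form the family $\mathcal Q$ of matrices $Q(\widetilde a,\widetilde b)$, where every candidate type ranges over a grid of mesh $1/\lceil T^{1/\min(s,1)}\rceil$.
2. Choose $\widehat Q\in\mathcal Q$ to minimize $\langle X,QX\rangle+\langle Y,QY\rangle$.
3. Report $\widehat\beta=\widehat\beta(\widehat Q)$.

Let $\mu_1=\mathbb EX$ and $\mu_2=\mathbb EY$. The amount of baseline that $Q$ fails to remove is
$$e(Q)=\langle\mu_1,Q\mu_1\rangle+\langle\mu_2,Q\mu_2\rangle.$$

**Lemma 2.** Let $\mathcal Q$ be any finite nonrandom family of positive semidefinite matrices with unit diagonal, $\|Q\|\le C$ and $\|Q-I\|_F^2\le D$. Put $H=1+\log|\mathcal Q|$. For every $x\ge1$, steps 2 and 3 give, with probability at least $1-e^{-x}$,
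$$|\widehat\beta-\beta|\le\frac{C}{NT}\Big\{\min_{Q\in\mathcal Q}e(Q)+x\big(\sqrt{DH}+H+\sqrt{NT}\big)\Big\}.$$

Fitting a baseline with $D$ free coefficients would cost $D+H$ in squared error. Partial regression pays only $\sqrt{DH}+H$. With $D\asymp k^2$ and $H\asymp n\log n$, this saving produces the middle regime of Theorem 1.

## 5. Generalization to other shapes and estimands

### 5.1 Unequal dimensions

Define
$$r_{N,T}=N^{-2s/d}+\Big(\frac{\log T}{NT^2}\Big)^{s/(2s+d)}+\frac{\log T}{T}$$
and
$$\gamma^*=\begin{cases}2d/(d+4s),&s\le d/4,\\ \min\{4s/d,\ 1+d/(2s)\},&s>d/4.\end{cases}$$
We have $\gamma^*>1$ unless $s=d/4$.

**Theorem 2.** Let $N\ge T$, with $T$ sufficiently large.

(a) The estimator of Section 4.2 satisfies $\Pr(|\widehat\beta-\beta|>Cx\,r_{N,T})\le e^{-x}$ for all $x\ge1$. Hence $\mathcal R_{N,T}\le Cr_{N,T}$.

(b) For every such $N$ and $T$,
$$\mathcal R_{N,T}\ge c\Big\{\frac{\log T}{\sqrt{NT}}+N^{-2s/d}\Big\}.$$

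(c) If $N\le T^\gamma$ for a fixed $\gamma<\gamma^*$, then $\mathcal R_{N,T}\asymp r_{N,T}$.

Part (b) excludes the parametric rate however $N$ and $T$ diverge. Part (a) also gives a uniformly valid confidence interval whose length is of order $r_{N,T}$.

### 5.2 Heterogeneous effects

The upper bound uses exogeneity only through $\sum_{i,t}\mathbb E[U_{it}V_{it}]=0$. Suppose that $\mathbb EX_{it}$ and $\mathbb EY_{it}$ are smooth functions of the types, and that the cells are independent and sub-Gaussian. Then (1) holds, with this weaker form of exogeneity, for
$$\beta=\frac{\sum_{i,t}\operatorname{Cov}(X_{it},Y_{it})}{\sum_{i,t}\operatorname{Var}(X_{it})}.$$
Theorem 2(a) therefore applies to this ratio, provided it is bounded and the average variance of $X_{it}$ is bounded below.

Consider a binary treatment that is unconfounded given the types, with propensity $e_{it}$ and mean effect $\tau_{it}$. The ratio then equals $\sum e_{it}(1-e_{it})\tau_{it}/\sum e_{it}(1-e_{it})$, the overlap-weighted effect of Li, Morgan and Zaslavsky (2018). Our lower bounds use Gaussian regressors, and we do not claim them for the binary submodel.

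## 6. Discussion

For nearly square arrays, latent types have three different costs. They do not change the rate when $s<d/4$. They cost a power of $n$ when $d/4<s<d$, and exactly a factor of $\log n$ when $s\ge d$. No finite amount of smoothness removes this last factor.

Several questions remain. The estimator uses $s$ and $d$ and requires an exhaustive search. It is therefore a statistical benchmark, and we report no simulations. We do not know whether a polynomial-time method can attain its rate in every regime. A factor of $(\log n)^{1/6}$ separates our bounds at the single value $s=d/4$. For $N\ge T^{\gamma^*}$ we have not determined the exact rate. Finally, the upper bound relies on independence across cells, although the lower bounds apply to any larger model that permits dependence.

# Supplementary Material

We use three standard results.

*Hanson–Wright inequality* (Rudelson and Vershynin, 2013). Let $Z$ have independent centered coordinates with bounded sub-Gaussian norms, and let $G$ be a fixed matrix. With probability at least $1-2e^{-y}$,
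$$|Z^\top GZ-\mathbb EZ^\top GZ|\le C(\|G\|_F\sqrt y+\|G\|y).$$

*Matrix Rademacher series* (Tropp, 2012). Let $G_i$ be fixed $k\times k$ matrices with $\|\sum G_iG_i^\top\|\le p$ and $\|\sum G_i^\top G_i\|\le p$. For independent uniform signs $\sigma_i$,
$$\Pr\Big(\Big\|\sum\sigma_iG_i\Big\|\ge x\Big)\le2k\,e^{-x^2/(2p)}.$$

*Mehler's formula.* For $0<\rho<1$ and the probabilists' Hermite polynomials $\mathrm{He}_j$,
$$\mathsf M_\rho(\xi,\xi'):=\frac1{\sqrt{1-\rho^2}}\exp\Big\{\frac{2\rho\xi\xi'-\rho^2(\xi^2+\xi'^2)}{2(1-\rho^2)}\Big\}=\sum_{j\ge0}\frac{\rho^j}{j!}\mathrm{He}_j(\xi)\mathrm{He}_j(\xi').$$

## S1. Proof of Lemma 1 in Section 4.1

Let $m=\binom{r+d}{d}$. The projection $P_j$ is block diagonal over the level-$j$ cubes, and each block has rank at most $m$. Since $0\preceq W_j\preceq I$,
$$\operatorname{tr}W_{j-1}\le\operatorname{tr}P_j\le m2^{jd}. \tag{4}$$

*Diagonal and Frobenius norm.* Each $A_j$ is positive semidefinite, and $\operatorname{diag}(A_j)=W_j-W_{j-1}$. The sum telescopes, so $\operatorname{diag}(A)=I$. The off-diagonal part of $A_j$ is that of $-W_j^{1/2}P_jW_j^{1/2}$, whose Frobenius norm is at most $(m2^{jd})^{1/2}$. Summing over $j$ gives $\|A-I\|_F\le C\sqrt k$.

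*Operator norm.* Within one cube, at most $2m$ indices have $(P_j)_{ii}>1/2$. Make each of them a singleton class, and put the remaining indices of the cube in one class.

A positive semidefinite matrix partitioned into at most $2m+1$ classes is bounded by $2m+1$ times its block-diagonal part. On the large class, the block of $I-P_j$ is bounded by $I$, and hence by twice its own diagonal. Therefore
$$I-P_j\preceq(4m+2)\operatorname{diag}(I-P_j).$$
Conjugating by $W_j^{1/2}$ and summing over $j$ gives $A\preceq(4m+2)I$.

*Approximation.* Let $v=(f(a_i,b_t))_i$ be a column of $M$. Taylor expansion on each cube gives $v=v_j+\delta_j$, with $v_j\in\mathcal P_j$ and $\|\delta_j\|_\infty\le C2^{-js}$. Since $A_jv_j=0$ and $A_j\preceq W_j$,
$$v^\top A_jv\le C2^{-2js}\operatorname{tr}W_j.$$
Also $v^\top W_{-1}v\le mL^2$. By (4) and $k\le N$,
$$v^\top Av\le C\Big\{Nk^{-2s/d}+1+\sum_{j<J}2^{j(d-2s)}\Big\}\le C\{Nk^{-2s/d}+\log(2k)\}.$$
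The sum over $j$ is bounded when $s>d/2$.

Finally, $Q=I\otimes(I-\Pi)+A\otimes\Pi$ is positive semidefinite and has bounded norm. The matrix $Q-I=(A-I)\otimes\Pi$ has zero diagonal, and its squared Frobenius norm is at most $Ck\cdot mk$. Moreover,
$$\langle M,QM\rangle\le\|M(I-\Pi)\|_F^2+\operatorname{tr}(M^\top AM).$$
Taylor expansion in $b_t$ bounds the first term by $CNTk^{-2s/d}$. The bound on $v^\top Av$ controls the second. ∎

## S2. Proofs of Lemma 2 and Theorem 2(a)

*Proof of Lemma 2.* Write $X=\mu_1+E_1$ and $Y=\mu_2+E_2$, where $E_1=V$ and $E_2=\beta V+U$. Put $\kappa=x(\sqrt{DH}+H+\sqrt{NT})$.

Apply the Hanson–Wright inequality to the vectors $E_u\pm E_v$, with $G=I$ and with $G=Q-I$. The latter forms have mean zero because $Q-I$ has zero diagonal. The linear form $\langle\mu_u,QE_v\rangle$ is sub-Gaussian, with variance proxy at most $C\|Q\mu_u\|^2\le Ce(Q)$. Polarization and a union bound now show that, with probability at least $1-e^{-x}$,
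$$|\langle E_u,QE_v\rangle-\mathbb E\langle E_u,E_v\rangle|\le C\kappa,\qquad|\langle\mu_u,QE_v\rangle|\le C\sqrt{e(Q)\kappa},$$
simultaneously for all $Q\in\mathcal Q$ and $u,v\in\{1,2\}$.

On this event, the criterion in step 2 equals $e(Q)$ plus a constant independent of $Q$, up to an error of at most $e(Q)/2+C\kappa$. Hence
$$e(\widehat Q)\le3\min_Qe(Q)+C\kappa.$$

Let $\epsilon=\min_Qe(Q)+\kappa$ and $\sigma^2=\sum_{i,t}\mathbb EV_{it}^2\ge NT/2$. We have $\mathbb E\langle E_1,E_2\rangle=\beta\sigma^2$ and $|\langle\mu_1,Q\mu_2\rangle|\le e(Q)$. Therefore
$$\langle X,\widehat QX\rangle=\sigma^2+O(\epsilon),\qquad\langle X,\widehat QY\rangle=\beta\sigma^2+O(\epsilon).$$
If $\epsilon\le cNT$, the ratio is within $C\epsilon/(NT)$ of $\beta$. Otherwise the same bound follows from truncation. ∎

*Proof of Theorem 2(a).* The family in step 1 has $D\le Ck^2$ and $H\le CN\log T$. Rounding the true types to the grid changes each entry of $\mu_1$ and $\mu_2$ by at most $C/T$. Lemma 1, applied at the rounded types, gives
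$$\frac{\min_Q e(Q)}{NT}\le C\Big\{k^{-2s/d}+\frac{\log(2N)}N+\frac1{T^2}\Big\}.$$
Since $N\ge T$, Lemma 2 bounds the error by
$$Cx\Big\{k^{-2s/d}+\frac{k\sqrt{\log T}}{T\sqrt N}+\frac{\log T}T\Big\}.$$
For our choice of $k$, this is at most $Cx\,r_{N,T}$. ∎

## S3. Reduction of the lower bounds to a second moment

A prime denotes an independent copy.

**Lemma 3.** Let $\Xi_{it}=\Theta(u_i,v_t)$. The labels $u_i,v_t\in\{1,\dots,K\}$ and the table $\Theta$ may be random, and $|\Theta|\le C_1$. Let $\mathcal E$ be an event concerning these variables, with probability at least $1/2$. Define
$$S=\mathbb E\Big[1_{\mathcal E}1_{\mathcal E'}\prod_{i,t}\mathsf M_\rho(\Xi_{it},\Xi'_{it})\Big].$$
There is a constant $c_1=c_1(s,d,L,C_1)>0$ with the following property. If $\rho\le\min\{1/2,c_1K^{-2s/d}\}$, then every estimator satisfies
$$\Pr(|\widehat\beta-\beta|\ge\rho/4)\ge\frac1{8(1+S)}$$
under some member of the model with homoskedastic Gaussian errors.

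*Proof.* Place the labels at centers $x_1,\dots,x_K$ of distinct grid cubes of side $\delta=1/\lceil K^{1/d}\rceil$. Take a smooth function $\chi$ supported in $(-1/2,1/2)^d$ with $\chi(0)=1$. Set
$$g(a,b)=h(a,b)=\sqrt{\rho/2}\sum_{u,v}\Theta(u,v)\,\chi\Big(\frac{a-x_u}\delta\Big)\chi\Big(\frac{b-x_v}\delta\Big).$$
The bumps have disjoint supports, so the Hölder norm is at most $CC_1\sqrt\rho\,\delta^{-s}$. This is at most $L$ when $c_1$ is small.

Let $\mathbb P_1$ be the mixture with these baselines, types $a_i=x_{u_i}$ and $b_t=x_{v_t}$, slope $\beta=0$, and independent $N(0,1-\rho)$ errors. Put $Z_\pm=(X\pm Y)/\sqrt2$. Under $\mathbb P_1$, the array $Z_+$ equals $\sqrt\rho\,\Xi$ plus $N(0,1-\rho)$ noise, and $Z_-$ is independent $N(0,1-\rho)$ noise.

Under $\mathbb P_0$, let $Z_+$ have independent $N(0,1)$ entries, and let $Z_-$ be as before. Then $\operatorname{Var}X_{it}=1-\rho/2$ and $\operatorname{Cov}(X_{it},Y_{it})=\rho/2$. Thus $\mathbb P_0$ belongs to the model, with $g=h=0$ and slope $\rho/(2-\rho)\ge\rho/2$.

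Let $\Lambda$ be the density, relative to $\mathbb P_0$, of the part of $\mathbb P_1$ arising from $\mathcal E$. Then $1/2\le\mathbb E_0\Lambda\le1$. A Gaussian integral in each cell gives $\mathbb E_0\Lambda^2=S$. By Cauchy–Schwarz,
$$\tfrac14\le(\mathbb E_0\Lambda)^2\le\mathbb E_0\min(\Lambda,1)\cdot\mathbb E_0\{\Lambda\max(\Lambda,1)\}\le(1+S)\,\mathbb E_0\min(\Lambda,1).$$
The two error probabilities of any test of $\mathbb P_0$ against $\mathbb P_1$ sum to at least $\mathbb E_0\min(\Lambda,1)$. The slopes differ by at least $\rho/2$, which proves the claim. ∎

## S4. The overlap of two random labelings

Let $\psi(x)=x^2e^{4x}$. Call a labeling of $n$ items by $\{1,\dots,k\}$ *balanced* if no label is used more than $2n/k$ times.

**Lemma 4.** Let $(z_i,z_i',\sigma_i)$, $i\le n$, be independent and uniform on $\{1,\dots,k\}^2\times\{\pm1\}$. Define
$$R=\sum_{i\le n}\sigma_i\mathbf e_{z_i}\mathbf e_{z_i'}^\top,\qquad p=2n/k,$$
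where $\mathbf e_z$ is a coordinate vector. Let $\mathcal B$ be the event that both $z$ and $z'$ are balanced. On $\mathcal B$, we have $\|R\|\le p$ and $\|R\|_F^2\le pn$. For $0\le\theta p\le(\log k)/8$,
$$\mathbb E\big[1_{\mathcal B}\exp\{\theta(\|R\|_F^2-n)\}\big]\le e^{\psi(\theta p)}.$$

*Proof.* On $\mathcal B$, all absolute row and column sums of $R$ are at most $p$. The absolute entries sum to at most $n$. These facts give the two norm bounds.

Let $S_i$ be the $i$th partial sum of $R$. Let $\mathcal B_i$ be the event that neither labeling uses a label more than $p$ times among the first $i$ items. These events decrease to $\mathcal B$.

Put $\zeta=8\theta^2e^{4\theta p}/k^2$, and recall that $\cosh y\le1+y^2e^{|y|}/2$. On $\mathcal B_{i-1}$, for $0\le t\le2\theta$,
$$\mathbb E\big[e^{t\|S_i\|_F^2}\mid\text{past}\big]=e^{t+t\|S_{i-1}\|_F^2}\,\frac1{k^2}\sum_{u,v}\cosh\{2t(S_{i-1})_{uv}\}\le e^{t+(t+\zeta)\|S_{i-1}\|_F^2}.$$
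The range of $\theta$ gives
$$n\zeta=\theta\cdot\frac{4\theta p\,e^{4\theta p}}k\le\theta\cdot\frac{\log k}{2\sqrt k}\le\theta.$$
We may therefore iterate backward with $t_i=\theta+(n-i)\zeta\le2\theta$. This yields
$$\mathbb E\big[1_{\mathcal B}e^{\theta\|R\|_F^2}\big]\le\exp\Big(\sum_it_i\Big)\le\exp(n\theta+n^2\zeta/2).$$
Finally, $n^2\zeta/2=\psi(\theta p)$. ∎

## S5. Two hidden checkerboards

Draw labels $z_i,w_t\in\{1,\dots,k\}$ and signs $\varepsilon_i,\eta_t$ independently and uniformly. For a $k\times k$ sign matrix $B$, set
$$\Xi_{it}=\varepsilon_i\eta_tB_{z_iw_t}.$$
This has the form required in Lemma 3, with $K=2k$. Let $\mathcal E$ be the event that both $z$ and $w$ are balanced.

**Lemma 5.** Let $N\ge T$ and $k_0\le k\le T/\log^3T$, where $k_0$ is a large absolute constant. Let $\rho\le1/2$ and $\lambda=\rho/(1-\rho^2)$. Then $\Pr(\mathcal E)\ge1/2$. Moreover, $S$ is bounded by an absolute constant in each of the following cases.

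(A) $k$ is a power of two, $B$ is a fixed Hadamard matrix, and
$$NT\lambda^2(1+\lambda^2T^2e^{\lambda T})\le k.$$

(B) $B$ has independent uniform signs, and
$$\lambda\le\frac{k^2}{8NT},\qquad\lambda^2\le\frac{k^2\log k}{64NT^2}.$$

*Proof.* A Chernoff bound gives $\Pr(\mathcal E^c)\le2ke^{-T/(3k)}\le1/2$.

In both cases $NT\lambda^2\le k$, and so $NT\rho^4\le k^2/(NT)\le1$. Also
$$-\tfrac12\log(1-\rho^2)-\frac{\rho^2}{1-\rho^2}=-\frac{\lambda^2}2+O(\rho^4).$$
The entries of $\Xi$ are signs, so the definition of $\mathsf M_\rho$ gives
$$S\le C\,\mathbb E\big[1_{\mathcal E}1_{\mathcal E'}\exp\{\lambda\langle\Xi,\Xi'\rangle-NT\lambda^2/2\}\big]. \tag{5}$$

Let $R_1$ and $R_2$ be the matrices of Lemma 4 formed from $(z_i,z_i',\varepsilon_i\varepsilon_i')$ and $(w_t,w_t',\eta_t\eta_t')$. They are independent. Put
$$p=2N/k,\qquad q=2T/k,\qquad\Delta=\|R_2\|_F^2-T.$$
In the remaining expectations we omit the indicators of balance.

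**Case (A).** Let $G=BR_2B^\top$. Then
$$\langle\Xi,\Xi'\rangle=\sum_i\varepsilon_i\varepsilon_i'G_{z_iz_i'}.$$
Given the column labels, each $G_{uv}$ is a sum of $T$ independent uniform signs. Hence $G_*=\max_{u,v}|G_{uv}|\le T$. Orthogonality of $B$ gives $k^{-2}\sum G_{uv}^2=T+\Delta$. Consequently,
$$k^{-2}\sum G_{uv}^4\le TG_*^2+T^2\Delta_+.$$

Drop the balance restriction on the rows and average over them. Using $\cosh y\le1+y^2/2+y^4e^{|y|}$, we obtain
$$e^{-NT\lambda^2/2}\Big(k^{-2}\sum_{u,v}\cosh\lambda G_{uv}\Big)^N\le\exp(\theta\Delta_++\nu TG_*^2),$$
where $\nu=N\lambda^4e^{\lambda T}$ and $\theta=N\lambda^2+\nu T^2\le k/T$.

Since $2\theta q\le4$, Lemma 4 gives $\mathbb Ee^{2\theta\Delta_+}\le1+e^{\psi(4)}$.

Sub-Gaussianity gives $\mathbb Ee^{G_{uv}^2/(4T)}\le\sqrt2$, and hence $\mathbb Ee^{G_*^2/(4T)}\le\sqrt2k^2$. Because $8\nu T^2\le8k/T\le1$, Jensen's inequality yields
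$$\mathbb Ee^{2\nu TG_*^2}\le(\sqrt2k^2)^{8k/T}\le C.$$
Cauchy–Schwarz now bounds (5).

**Case (B).** Here $\langle\Xi,\Xi'\rangle$ is a bilinear form in $B$ and $B'$, with matrix $R_1\otimes R_2$. Put
$$F=\|R_1\|_F^2\|R_2\|_F^2,\qquad\omega=\lambda^2\|R_1\|^2\|R_2\|^2\le(\lambda pq)^2\le1/4.$$
Since $\cosh y\le e^{y^2/2}$, replacing first $B$ and then $B'$ by standard Gaussian matrices can only increase the exponential moment. If $\tau_j$ are the singular values of $R_1\otimes R_2$, then
$$\mathbb E_{B,B'}e^{\lambda\langle\Xi,\Xi'\rangle}\le\prod_j(1-\lambda^2\tau_j^2)^{-1/2}\le\exp\{\lambda^2F(1+\omega)/2\}.$$
After subtracting $NT\lambda^2/2$, the exponent is at most $\lambda^2(F-NT)_++\omega\lambda^2NT/2$. By Cauchy–Schwarz, it suffices to bound
$$I_1=\mathbb Ee^{2\lambda^2(F-NT)},\qquad I_2=\mathbb Ee^{\omega\lambda^2NT}.$$

*Bound on $I_1$.* Write
$$F-NT=(T+\Delta)(\|R_1\|_F^2-N)+N\Delta.$$
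Condition on $R_2$ and put $\theta=2\lambda^2(T+\Delta)$. Since $T+\Delta\le qT$,
$$\theta p\le8\lambda^2NT^2/k^2\le(\log k)/8.$$
Lemma 4, applied to the rows, gives
$$I_1\le\mathbb E\exp\{2\lambda^2N\Delta+\psi(\theta p)\}.$$
Put $\alpha=\lambda^2NT/k$. Then $\alpha\le k\log k/(64T)\le1/8$ and $2\lambda^2Nq=4\alpha$. We split according to the size of $\Delta$.

If $\Delta\le T$, then $\theta p\le8\alpha\le1$. By Lemma 4 for the columns, this event contributes at most $e^{\psi(1)+\psi(1/2)}$.

If $\Delta>T$, then $\psi(\theta p)\le\sqrt k\log^2k$, and
$$1\{\Delta>T\}\le e^{(\Delta-T)/q}=e^{\Delta/q-k/2}.$$
By Lemma 4 again, this event contributes at most
$$\exp\{\sqrt k\log^2k-k/2+\psi(3/2)\}\le C.$$

*Bound on $I_2$.* Use $\|R_2\|\le q$ to write
$$\omega\lambda^2NT\le y\,\frac{\|R_1\|^2}{2p},\qquad y=2pq^2\lambda^4NT\le\frac{k\log^2k}{256T}.$$
Given balanced row labels, $R_1$ is a Rademacher series with variance parameter at most $p$. Thus $\|R_1\|^2/(2p)$ is stochastically dominated by $\log(2k)$ plus a standard exponential variable. It follows that $I_2\le(2k)^y/(1-y)$, which is bounded because $k\le T/\log^3T$. ∎

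## S6. Proofs of Theorem 2(b), Theorem 2(c) and Theorem 1

In each application below, Lemma 3 with bounded $S$ gives $\mathcal R_{N,T}\ge c\rho$.

*The term $(\log T)/\sqrt{NT}$ in (b).* Take a power of two $k\asymp T^a$, where $a=\min\{1/2,d/(4s)\}$. Set $\rho=c(\log T)/\sqrt{NT}$. Since $\rho\le c(\log T)/T$, the smoothness condition of Lemma 3 holds for large $T$. The left side of condition (A) is at most $CT^{2c}\log^4T$. This is below $k$ when $c<a/2$ and $T$ is large, so Lemma 5 applies.

*The term $N^{-2s/d}$ in (b).* Give all rows distinct labels and all columns distinct labels, with $K=N$. Take $\mathcal E$ to be the whole space, and fix an integer $\ell\ge d/(2s)$.

Draw the entries of $\Theta$ independently from the $\ell$-point Gauss–Hermite law. This law is bounded and matches the first $2\ell-1$ standard normal moments. For independent $\xi,\xi'$ with this law and $\rho\le1/2$, Mehler's formula gives
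$$\mathbb E\mathsf M_\rho(\xi,\xi')=1+\sum_{j\ge2\ell}\frac{\rho^j}{j!}\{\mathbb E\,\mathrm{He}_j(\xi)\}^2\le1+(2\rho)^{2\ell}\,\mathbb E\mathsf M_{1/2}(\xi,\xi').$$
With $\rho=cN^{-2s/d}$, we obtain $S\le\exp(CNT\rho^{2\ell})\le C$. This completes (b).

*Part (c) when $s<d/4$.* The inequality $\gamma(1+4s/d)<2$ implies that $r_{N,T}\asymp N^{-2s/d}$. Parts (a) and (b) then suffice.

*Part (c) when $s>d/4$.* We first obtain the term $(\log T)/T$. Since $1\le\gamma<\gamma^*\le2$, we can choose $a$ with
$$\gamma-1<a<\min\{1,d/(2s)\}.$$
Take a power of two $k\asymp T^a$, and set $\rho=c(\log T)/T$. The smoothness condition holds because $2sa/d<1$. The left side of (A) is at most $CT^{\gamma-1+2c}\log^4T$, which is below $k$ for small $c$ and large $T$. Hence $\mathcal R_{N,T}\ge c(\log T)/T$.

It remains to obtain
$$r_2=\{\log T/(NT^2)\}^{s/(2s+d)},$$
and we may assume that $r_2\ge(\log T)/T$. Take
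$$k=\big\lfloor(NT^2/\log T)^{d/(4s+2d)}\big\rfloor,\qquad\rho=cr_2.$$
Then
$$r_2\asymp k^{-2s/d}\asymp\frac{k\sqrt{\log T}}{T\sqrt N}.$$
Because $\gamma<4s/d$, we have $k\le T/\log^3T$ for large $T$. Also $\log k\asymp\log T$. For small $c$, the smoothness condition and the second inequality in (B) therefore hold.

The assumption $r_2\ge(\log T)/T$ gives $\sqrt{N\log T}\le Ck$. Hence $\rho\le Cc\,k^2/(NT)$, which is the first inequality in (B) for small $c$. Lemma 5 now gives $\mathcal R_{N,T}\ge cr_2$. Together with (a) and (b), this proves (c).

*Theorem 1.* If $N/T$ is bounded and $s\ne d/4$, then (c) applies with any $\gamma\in(1,\gamma^*)$. Comparing the three terms of $r_{N,T}$ gives the three regimes. At $s=d/4$, parts (a) and (b) give the stated bounds. ∎
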